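\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{hyp}{Assumption}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\real}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Spectral Determination of Smooth Spheres of Revolution]{Spectral Determination of Generic Smooth Spheres of Revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A generic $C^\infty$ metric of revolution on the two-sphere is determined, among all $C^\infty$ metrics of revolution, by the eigenvalues of its Laplacian. We assume neither analyticity nor mirror symmetry, any number of equators is allowed, and the angular momenta of the eigenfunctions are not part of the data. The statement holds in the sense of Baire category and also in the sense of measure: along the Cheeger deformation of any metric satisfying two explicit conditions, the exceptional parameters have Hausdorff dimension at most $1/2$.
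\end{abstract}

\maketitle

\section{Introduction}
The inverse spectral problem for a sphere of revolution
\begin{equation}\label{metric}
g=ds^2+a(s)^2\,d\theta^2,\quad 0\le s\le L,
\end{equation}
asks whether the profile $a$ can be recovered from the eigenvalues of the Laplacian. Here $a>0$ on $(0,L)$, $a'(0)=-a'(L)=1$, and $a$ has a smooth extension which is odd about $0$ and about $L$. We write $\mathcal R$ for the space of smooth $O(2)$-invariant metrics on $S^2$ with the $C^\infty$ topology. It is a Baire space, and each of its elements has the form \eqref{metric}. We call $g\in\mathcal R$ \emph{spectrally determined} if every $\tilde g\in\mathcal R$ with the same eigenvalues and multiplicities is isometric to $g$.

Separation of variables splits the spectrum into sets $\Lambda_m$, $m\ge0$, belonging to the eigenfunctions $u(s)e^{\pm im\theta}$. Each $\Lambda_m$ is the spectrum of a Sturm--Liouville problem with simple eigenvalues. It is counted once if $m=0$ and twice otherwise. Br\"uning and Heintze \cite{BH} observed that $\Lambda_0$ can therefore be heard, as the set of eigenvalues of odd multiplicity. They deduced that isospectral \emph{mirror symmetric} surfaces of revolution are isometric. Zelditch \cite{Zelditch} removed the symmetry and proved that the spectrum is injective on a residual class of \emph{real analytic} metrics with a single equator. In the introduction of that paper he asks whether analyticity can be relaxed to smoothness, and whether surfaces that are not of this simple type can be treated. He also points out that one would like to drop the hypotheses on the second metric.

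We give affirmative answers for generic metrics: \emph{the spectrally determined metrics form a dense $G_\delta$ subset of $\mathcal R$}. The second metric is an arbitrary smooth sphere of revolution. Our generic conditions differ from Zelditch's conditions on the length spectrum, and we do not decide whether every element of $\mathcal R$ is spectrally determined.

For smooth metrics without mirror symmetry, the published results we know of use labelled data. The joint, or equivariant, spectrum records the angular momentum $m$ of each eigenvalue. It was used by Gurarie \cite{Gurarie}, by Dryden, Guillemin, and Sena-Dias \cite{DGS}, and, for metrics with one equator, by Dryden, Macedo, and Sena-Dias \cite{DMS}; see \cite{Zelditch} for earlier references. Abbondandolo and Mazzucchelli \cite{AM} have recently studied the marked length spectrum. Our main task is to recover the labels. Wave invariants give Taylor coefficients along individual families of closed geodesics, which is why analyticity is useful in \cite{Zelditch}. We work with exact eigenvalues instead.

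The method comes from Bledsoe's study \cite{Bledsoe} of the inverse resonance problem on the line, which builds on Marletta, Shterenberg, and Weikard \cite{MSW}. There two Wronskians of Jost solutions are compared when only part of their zeros are known to match. One divides their Hadamard factorizations and controls what is left by high-energy asymptotics. In \cite{Bledsoe} the small zeros match. Here the large ones do, as in Hochstadt's problem \cite{Hochstadt}, and the quotient is rational. Smoothness of the metrics at the poles then forces every unmatched eigenvalue to be a multiple root of an explicit polynomial. The matching of the large zeros comes from a Borel--Cantelli argument along a deformation which moves $\Lambda_m$ with velocity $m^2+\mathcal O(1)$.

Section~\ref{scat} treats the sphere as a scattering problem on the line and proves the auxiliary statement on labelled data that we need. Sections~\ref{finite} and \ref{labels} recover the labels. The main results are Theorem~\ref{main} and Corollary~\ref{generic}. In the last section we check the hypotheses for an explicit class of surfaces.

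\section{Scattering theory}\label{scat}
In the coordinate $x=\int ds/a$ we have $g=\rho(x)(dx^2+d\theta^2)$ with $\rho=a^2$ and $x\in\real$. Smoothness at the poles means that $\rho(x)=e^{\mp2x}h_\pm(e^{\mp2x})$, where $h_\pm$ are smooth and positive on $[0,\infty)$. Let $K_-$ and $K_+$ be the Gauss curvatures at $s=0$ and $s=L$. For small $E>0$ the equation $\rho(x)=E$ has exactly two solutions $x_-(E)<x_+(E)$. Since $\rho'=2\rho\,da/ds$,
\begin{equation}\label{slopes}
\abs{\rho'(x_\pm(E))}=2E-K_\pm E^2+\mathcal O(E^3).
\end{equation}
Objects belonging to a second metric $\tilde g\in\mathcal R$ carry a tilde.

\begin{hyp}\label{curv}
The curvatures $K_-$ and $K_+$ are different.
\end{hyp}

\begin{thm}\label{labelled}
Let $g,\tilde g\in\mathcal R$. If $g$ satisfies Assumption~\ref{curv} and $\Lambda_m=\tilde\Lambda_m$ for all $m\ge1$, then $g$ and $\tilde g$ are isometric.
\end{thm}

We prepare the proof with four lemmas. The function $u(x)e^{im\theta}$ solves the eigenvalue equation if and only if
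\begin{equation}\label{se}
u''=(m^2-\lambda\rho)u.
\end{equation}
For $\lambda\in\mathbb C$ and $\re m\ge0$, this equation has Jost solutions $f^\pm=e^{\mp mx}F^\pm$, where
\begin{equation*}
F^-(x)=1-\lambda\int_{-\infty}^x\frac{1-e^{-2m(x-y)}}{2m}\,\rho(y)F^-(y)\,dy
\end{equation*}
and $F^+$ is defined symmetrically. The fraction has modulus at most $x-y$, and $\rho(y)\le Ce^{2y}$. Hence the $n$th iterate is at most $(C\abs\lambda e^{2x})^n/(n!)^2$, and for fixed $x$
\begin{equation}\label{Fbound}
\abs{F^\pm(x)}+\abs{F^{\pm\prime}(x)}\le C\exp(C\abs\lambda^{1/2})
\end{equation}
uniformly in $m$. The Jost solutions are entire in $\lambda$, holomorphic in $\re m>0$, and continuous up to $\re m=0$. With $[u,v]=uv'-u'v$, we set
\begin{equation*}
w(\lambda,m)=[f^+,f^-].
\end{equation*}

\begin{lem}\label{wequal}
For every integer $m\ge1$,
\begin{equation}\label{hadamard}
w(\lambda,m)=2m\prod_{\mu\in\Lambda_m}\left(1-\frac\lambda\mu\right).
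\end{equation}
If $\Lambda_m=\tilde\Lambda_m$ for all $m\ge1$, then $w=\tilde w$ on $\mathbb C\times\set{\re m\ge0}$.
\begin{proof}
For an integer $m\ge1$, the Wronskian vanishes exactly when \eqref{se} has a nonzero bounded solution, that is, when $\lambda\in\Lambda_m$. At such a point $f^\pm$ are real and proportional, so $\partial_\lambda w=-\int\rho f^+f^-\,dx\neq0$. By \eqref{Fbound} the order of $w(\cdot,m)$ is at most $1/2$, and $w(0,m)=2m$. Hadamard's theorem gives \eqref{hadamard}.

If the sets agree, then for fixed $\lambda$ the function $(w-\tilde w)/(m+1)$ is bounded and holomorphic in $\re m>0$ and vanishes at the positive integers. These violate the Blaschke condition, so the function is zero.
\end{proof}
\end{lem}

This passage to complex angular momenta is standard; see \cite{DKN,GGHN}. We also need the Liouville--Green approximation \cite[Chapter 10]{Olver}. Let $p$ be smooth and positive on a closed interval. At an infinite end, suppose that $p$ tends to a positive constant exponentially fast, with exponentially decaying derivatives. As $z\to\infty$ in $\re z\ge0$, the equation $u''=z^2pu$ has solutions with the differentiable expansions
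\begin{equation}\label{LG}
\begin{gathered}
u_\pm\sim\Sigma^{-1/2}\exp\left(\pm\int\Sigma\,dx\right),\\
\Sigma= z\sqrt p+\frac1z\left(\frac{p''}{8p^{3/2}}-\frac{5p'^2}{32p^{5/2}}\right)+\mathcal O(z^{-3}).
\end{gathered}
\end{equation}
If the interval reaches $\mp\infty$, then $u_\pm$ is a multiple of the Jost solution at that end. For $p<0$ we apply this to $-p$ and $-iz$.

The next lemma uses the two semiclassical invariants of \cite{CdV,DMS}.

\begin{lem}\label{ends}
Suppose $w=\tilde w$ and $g$ satisfies Assumption~\ref{curv}. After $\tilde\rho(x)$ is replaced by $\tilde\rho(\pm x+x_0)$ with a suitable sign and constant, $\rho-\tilde\rho$ has compact support.
\begin{proof}
For $\tau>0$ take $p=1+\tau\rho$ in \eqref{LG}. An integration by parts gives, as $z\to+\infty$,
\begin{equation*}
\log\frac{w(-\tau z^2,z)}{2z}=z\int_\real(\sqrt{1+\tau\rho}-1)\,dx+\frac{\tau^2}{32z}\int_\real\frac{\rho'^2\,dx}{(1+\tau\rho)^{5/2}}+\mathcal O(z^{-3}).
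\end{equation*}
Expanding the two integrals in $\tau$, we see that $w$ determines $\int\rho^{k+1}dx$ and $\int\rho^k\rho'^2dx$ for all $k\ge0$. It therefore determines the images of the measures $dx$ and $\rho'^2dx$ under $\rho$. Their densities at small $E$ are $\sum_\pm\abs{\rho'(x_\pm(E))}^{-1}$ and $\sum_\pm\abs{\rho'(x_\pm(E))}$. So the unordered pair of slopes is the same for $\rho$ and $\tilde\rho$.

By \eqref{slopes} the two slopes differ for all small $E$. By continuity we may assume, after a reflection, that $x_\pm'=\tilde x_\pm'$ for small $E$. The constants $x_\pm-\tilde x_\pm$ are equal, because $\set{\rho>E}$ and $\set{\tilde\rho>E}$ have the same measure. A translation makes them zero.
\end{proof}
\end{lem}

Now fix a regular value $E>0$ of both $\rho$ and $\tilde\rho$, and restrict the Jost solutions to $\lambda=z^2$, $m=\sqrt E z$. Equation \eqref{se} becomes $u''=z^2pu$ with $p=E-\rho$. We write $z=re^{i\vartheta}$. Where $p<0$ we put $\sqrt p=-i\sqrt{\abs p}$, so that $\re(z\sqrt p)>0$ whenever $p\ne0$ and $0<\vartheta<\pi/2$. Define
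\begin{equation*}
P^-(x)=\int_{-\infty}^x\sqrt{(\rho-E)_+}\,dy,\qquad P^+(x)=\int_x^\infty\sqrt{(\rho-E)_+}\,dy,
\end{equation*}
and let $M^\pm=f^{\pm\prime}/f^\pm$.

\begin{lem}\label{growth}
Suppose $p(x)\neq0$. There are real numbers $N^\pm(x)$ such that, for each $\vartheta\in(0,\pi/2)$ and as $r\to\infty$,
\begin{equation*}
\frac{M^\pm(x)}{z}\to\mp\sqrt{p(x)},\qquad\frac{\log\abs{f^\pm(x)}}{r}\to N^\pm(x)\cos\vartheta+P^\pm(x)\sin\vartheta.
\end{equation*}
\begin{proof}
We treat $f=f^-$, with $N^-(x)=\sqrt Ex+\int_{-\infty}^x(\sqrt{p_+}-\sqrt E)\,dy$. Remove from $(-\infty,x]$ an interval of small length $\eta$ about each of the finitely many zeros of $p$. Across each removed interval $\log(\abs f+\abs{f'}/r)$ changes by at most $C\eta r$. On the unbounded remaining piece, \eqref{LG} describes $f$.

Let $[x_1,x_2]$ be one of the other pieces, and write $f=c_+u_++c_-u_-$ there, with $u_\pm(x_1)=1$. The equation gives
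\begin{equation*}
\im(z^{-2}f'\bar f)(x_1)=\im(z^{-2})\int_{-\infty}^{x_1}\abs{f'}^2dy<0,
\end{equation*}
whereas $\im(-\sqrt{p(x_1)}/z)$ is a positive multiple of $1/r$. Hence $M^-(x_1)/z$ stays a fixed distance away from $-\sqrt{p(x_1)}$, which is the limit of $u_-'(x_1)/z$. It follows that $\abs{c_+}$ is comparable to $\abs{f(x_1)}+\abs{f'(x_1)}/r$ and that $c_-=\mathcal O(\abs{c_+})$. Thus $M^-(x_2)/z\to\sqrt{p(x_2)}$, and $\log(\abs f+\abs{f'}/r)$ increases over the piece by $\int_{x_1}^{x_2}\re(z\sqrt p)\,dy+\mathcal O(1)$. Add the contributions, divide by $r$, and let $r\to\infty$ and then $\eta\to0$.
\end{proof}
\end{lem}

We use the local Borg--Marchenko theorem of Simon \cite{Simon} in the form given by Bennewitz \cite{Bennewitz}. Suppose two Schr\"odinger operators with real potentials have a regular endpoint at $0$, and their Weyl functions there differ by $\mathcal O(\exp(-\delta\abs\zeta^{1/2}))$, $\delta>0$, as the spectral parameter $\zeta$ tends to infinity on a non-real ray. Then the potentials agree near $0$.

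\begin{lem}\label{BM}
Suppose $\rho=\tilde\rho$ on $(-\infty,c]$ but on no larger half-line, and $p(c)\neq0$. For each $\vartheta\in(0,\pi/2)$,
\begin{equation*}
\limsup_{r\to\infty}\frac1r\log\abs{M^+(c)-\tilde M^+(c)}=0.
\end{equation*}
\begin{proof}
The upper limit is at most zero by Lemma~\ref{growth}. Suppose it is negative, and choose $c'>c$ so that $p$ and $\tilde p$ do not vanish on $[c,c']$. By the decomposition in the last proof, $M^+(c)$ is exponentially close to the logarithmic derivative at $c$ of the solution vanishing at $c'$. The same is true of $\tilde M^+(c)$.

The substitution $\sigma=\int_c^x\sqrt{\abs p}\,dy$, $v=bu$, $b=\abs p^{1/4}$, turns the equation into $v_{\sigma\sigma}=(\pm z^2+b_{\sigma\sigma}/b)v$. The functions $b$ and $\tilde b$ have the same Cauchy data at $\sigma=0$, so the two Weyl functions are exponentially close. Hence $b_{\sigma\sigma}/b=\tilde b_{\sigma\sigma}/\tilde b$, and then $b=\tilde b$, near $\sigma=0$. As $dx/d\sigma=b^{-2}$, we get $\rho=\tilde\rho$ near $c$, a contradiction.
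\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{labelled}]
By Lemmas~\ref{wequal} and \ref{ends}, we may assume that $w=\tilde w$ and that $\rho-\tilde\rho$ has compact support. Suppose $\rho\ne\tilde\rho$, and let $[c,d]$ be the convex hull of this support. Take $E$ as above and different from $\rho(c)$ and $\rho(d)$.

We have $f^-=\tilde f^-$ for $x\le c$ and $f^+=\tilde f^+$ for $x\ge d$. Since $w=\tilde w$, there are functions $\alpha$ and $\beta$, holomorphic in $\re z>0$ and continuous in $\re z\ge0$, with
\begin{equation*}
f^+-\tilde f^+=\alpha(z)f^-\quad(x\le c),\qquad f^--\tilde f^-=\beta(z)f^+\quad(x\ge d).
\end{equation*}
Evaluating far to the left or right and using \eqref{Fbound} and \eqref{LG}, we find that both are $\mathcal O(e^{C\abs z})$. For imaginary $z$, compute the constant
\begin{equation*}
[f^+(z),f^-(-z)]-[\tilde f^+(z),\tilde f^-(-z)]
\end{equation*}
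at $c$ and at $d$. The results are $-2m\alpha(z)$ and $2m\beta(-z)$. By Morera's theorem, $\alpha$ and $\beta$ extend to entire functions of exponential type with $\beta(-z)=-\alpha(z)$. They are real on the real axis, so
\begin{equation}\label{samemod}
\abs{\alpha(ir)}=\abs{\beta(ir)}.
\end{equation}

At $x=c$ we have $[f^+,\tilde f^+]=-\alpha w=-\alpha[\tilde f^+,f^-]$, that is,
\begin{equation*}
\alpha=\frac{f^+(c)}{f^-(c)}\cdot\frac{M^+(c)-\tilde M^+(c)}{M^-(c)-\tilde M^+(c)}.
\end{equation*}
By Lemmas~\ref{growth} and \ref{BM}, $\alpha\not\equiv0$, and its indicator $\limsup r^{-1}\log\abs{\alpha(re^{i\vartheta})}$ equals
\begin{equation*}
(N^+(c)-N^-(c))\cos\vartheta+(P^+(c)-P^-(c))\sin\vartheta
\end{equation*}
for $0<\vartheta<\pi/2$. The indicator of a nonzero entire function of exponential type is continuous \cite{Levin}, so its value at $\pi/2$ is $P^+(c)-P^-(c)$. In the same way the indicator of $\beta$ at $\pi/2$ is $P^-(d)-P^+(d)$. Since $P^++P^-$ is constant, \eqref{samemod} gives $P^-(c)=P^+(d)$.

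By Sard's theorem this holds for almost every $E>0$. Multiplying by $E^{k-3/2}$ and integrating, we get $\int_{-\infty}^c\rho^kdx=\int_d^\infty\rho^kdx$ for all $k\ge1$. So Lebesgue measure on the two half-lines has the same image under $\rho$. Comparing densities at small $E$ contradicts \eqref{slopes} and Assumption~\ref{curv}.
\end{proof}

\section{The effect of moving finitely many zeros of $w$}\label{finite}
\subsection{Outline of the recovery of the labels}
Let $g$ and $\tilde g$ be isospectral. We show below that the large points of each $\tilde\Lambda_n$ have a complete asymptotic expansion. In section~\ref{labels} we prove that, for typical $g$, the only such sequences in the spectrum of $g$ are the tails of the sets $\Lambda_m$. Thus $\tilde\Lambda_n$ and some $\Lambda_m$ differ by a finite set. The purpose of this section is to show that such a difference is visible in the Taylor series of $g$ at the poles.

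\subsection{The polynomials attached to the poles}
From now on $m\ge1$ is an integer, and primes denote derivatives in $s$ unless stated otherwise. With $v=\sqrt a\,u$, equation \eqref{se} becomes
\begin{equation}\label{bessel}
v''=(V_m-\lambda)v,\qquad V_m=\frac{m^2}{a^2}+\frac{(\sqrt a)''}{\sqrt a}=U+q,\qquad U=\frac{m^2-1/4}{s^2}.
\end{equation}
The function $q$ is smooth on $[0,L)$ and has a smooth even extension. Let $\varphi^-$ be the solution asymptotic to $s^{m+1/2}$ at $0$, and $\varphi^+$ the one asymptotic to $(L-s)^{m+1/2}$ at $L$. They are multiples of $\sqrt af^-$ and $\sqrt af^+$ by factors independent of $\lambda$. Therefore $[\varphi^+,\varphi^-]$ is a nonzero constant multiple of $w(\cdot,m)$.

Let $\sum q_is^{2i}$ be the Taylor series of $q$. The method of Frobenius gives a second formal solution
\begin{equation}\label{frob}
\psi=s^{1/2-m}\sum_{j\ge0}b_js^{2j}+\gamma_m\,p_m^-(\lambda)\,\varphi^-\log s,\qquad b_0=1.
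\end{equation}
Here $4j(j-m)b_j=-\lambda b_{j-1}+\sum_{i<j}q_ib_{j-1-i}$ for $0<j<m$, and for $j=m$ the left side is replaced by $2m\gamma_mp_m^-(\lambda)$. So there is a constant $\gamma_m\neq0$, depending only on $m$, for which $p_m^-$ is a monic polynomial of degree $m$. Its coefficients are polynomials in the Taylor coefficients of $a$ at $0$. When $q=0$ it is $\lambda^m$. We define $p_m^+$ in the same way at $s=L$ and put
\begin{equation*}
Q_m=p_m^-p_m^+.
\end{equation*}

\begin{thm}\label{square}
Let $g,\tilde g\in\mathcal R$ and $m,n\ge1$. Suppose $\Lambda_m$ and $\tilde\Lambda_n$ differ by a finite set, and let
\begin{equation*}
X(\lambda)=\prod_{\mu\in\Lambda_m\setminus\tilde\Lambda_n}(\lambda-\mu),\qquad\tilde X(\lambda)=\prod_{\mu\in\tilde\Lambda_n\setminus\Lambda_m}(\lambda-\mu).
\end{equation*}
Then $\deg X-\deg\tilde X=n-m$ and
\begin{equation}\label{squareid}
X^2Q_m=\tilde X^2\tilde Q_n.
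\end{equation}
In particular, every point of $\tilde\Lambda_n\setminus\Lambda_m$ is a multiple root of $Q_m$.
\end{thm}

\subsection{The asymptotics of $w$}
We write $\lambda=-\kappa^2$. A star denotes the substitution $\kappa\to-\kappa$ in a formal expression. An estimate containing a formal series means that the error has any prescribed order once the series is truncated far enough.

\begin{lem}\label{asymp}
There are a constant $C_m\neq0$ and a formal series $G(\kappa)=1+G_1\kappa^{-1}+\cdots$ with real coefficients such that, as $\kappa\to\infty$ in $\mathbb C$,
\begin{equation}\label{wasymp}
w(-\kappa^2,m)=C_m\kappa^{-2m}\left(e^{\kappa L}G+e^{-\kappa L}G^*+\mathcal O(\abs\kappa^{-\infty}e^{L\abs{\re\kappa}})\right).
\end{equation}
Moreover,
\begin{equation}\label{GG}
GG^*=\frac{\lambda^{2m}}{Q_m(\lambda)}
\end{equation}
and
\begin{equation}\label{G1}
2G_1=\lim_{\delta\to0}\left(\int_\delta^{L-\delta}V_m\,ds-\frac{2(m^2-1/4)}\delta\right).
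\end{equation}
\begin{proof}
We begin with a formal transformation operator, as in \cite[Chapter 12]{Olver}. If $y''=(\kappa^2+U)y$ and $Ty=Ay+By'$, then
\begin{equation*}
\begin{split}
(Ty)''-(\kappa^2+U+q)Ty&=\bigl(A''+2(\kappa^2+U)B'+U'B-qA\bigr)y\\
&\quad+(2A'+B''-qB)y'.
\end{split}
\end{equation*}
Take $A=\sum A_j\kappa^{-2j}$ and $B=\sum B_j\kappa^{-2j}$ with $A_0=1$ and $B_0=0$. The right side vanishes if
\begin{equation*}
2B_{j+1}'=qA_j-A_j''-2UB_j'-U'B_j,\qquad2A_j'=qB_j-B_j''.
\end{equation*}
We impose $A_j(0)=B_j(0)=0$ for $j\ge1$. Since $2UB_j'+U'B_j=2(m^2-1/4)s^{-1}(B_j/s)'$, induction shows that $A_j$ is smooth and even and $B_j$ is smooth and odd.

The operator $T$ multiplies Wronskians by
\begin{equation*}
\Omega=A(A+B')-B(A'+(\kappa^2+U)B),
\end{equation*}
and the equations for $A$ and $B$ give $\Omega'=0$. Evaluating at $s=0$, we find
\begin{equation}\label{Omega}
\Omega=n_+n_-,\qquad n_\pm=1+(1/2\pm m)B'(0).
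\end{equation}

Let $\varphi_0=m!\,(2/\kappa)^m\sqrt s\,I_m(\kappa s)$ and $\psi_0$ be $\varphi^-$ and \eqref{frob} in the case $q=0$. Regard them as Frobenius series in $s$ over the field of formal Laurent series in $\kappa^{-2}$. Then $T$ sends them to Frobenius solutions of \eqref{bessel}. The leading powers of $s$ show that $T\varphi_0=n_+\varphi^-$ and that $T\psi_0-n_-\psi$ is a multiple of $\varphi^-$. The coefficient of $\log s$ in $T\psi_0$ is $\gamma_m\lambda^mT\varphi_0$. Comparison with \eqref{frob} gives
\begin{equation}\label{npm}
n_+\lambda^m=n_-p_m^-(\lambda).
\end{equation}

Next we check that $T\varphi_0/n_+$ is a true asymptotic expansion of $\varphi^-$. Let $\re\kappa\ge0$ and $\omega(s)=s/(1+\abs\kappa s)$. The solution $\varphi_0$ and the variation of constants kernel $\mathcal G$ of $y''=(\kappa^2+U)y$ satisfy, for $0<\sigma\le s$,
\begin{gather*}
\abs{\varphi_0(s)}\le C\omega(s)^{m+1/2}e^{s\re\kappa},\\
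\abs{\mathcal G(s,\sigma)}+\omega(s)\abs{\partial_s\mathcal G(s,\sigma)}\le C\omega(s)^{m+1/2}\omega(\sigma)^{1/2-m}e^{(s-\sigma)\re\kappa};
\end{gather*}
see \cite[Appendix A]{KST}. Truncate $A$, $B$, and $n_+$ after the term $\kappa^{-2N}$. The error $\mathcal E=n_+\varphi^--T\varphi_0$ is $o(s^{m+1/2})$ at $0$, and so
\begin{equation*}
\mathcal E(s)=\int_0^s\mathcal G(s,\sigma)\left(q\mathcal E+2\kappa^{-2N}B_{N+1}'\varphi_0\right)(\sigma)\,d\sigma.
\end{equation*}
Iteration gives $\abs{\mathcal E}+\omega\abs{\mathcal E'}\le C_N\abs\kappa^{-2N}\omega^{m+1/2}e^{s\re\kappa}$ on $(0,L/2]$.

At $s=L/2$, Hankel's expansion reads $\varphi_0\sim C\kappa^{-m-1/2}(y+\epsilon y^*)$. Here $\epsilon=\pm i(-1)^m$ for $\pm\im\kappa\ge0$, and
\begin{equation*}
y=e^{\kappa s}\left(1-\frac{m^2-1/4}{2\kappa s}+\cdots\right),\qquad[y^*,y]=2\kappa.
\end{equation*}
Thus $\varphi^-\sim C\kappa^{-m-1/2}(Y+\epsilon Y^*)$, where $Y=Ty/n_+=e^{\kappa s}(1+Y_1/\kappa+\cdots)$ is a formal solution of \eqref{bessel}. The other pole gives $\varphi^+\sim C\kappa^{-m-1/2}(Z+\epsilon Z^*)$ with $Z=e^{\kappa(L-s)}(1+Z_1/\kappa+\cdots)$. By \eqref{Omega}, \eqref{npm}, and their analogues at $s=L$,
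\begin{equation}\label{YY}
[Y^*,Y]=\frac{2\kappa\lambda^m}{p_m^-},\qquad[Z,Z^*]=\frac{2\kappa\lambda^m}{p_m^+}.
\end{equation}

The transport equations determine a formal solution with the factor $e^{-\kappa s}$ up to a series independent of $s$. Hence $Z=e^{\kappa L}\Theta Y^*$ for a series $\Theta(\kappa)$, and \eqref{YY} gives $\Theta\Theta^*=p_m^-/p_m^+$. Define $G$ by $[Z,Y]=2\kappa e^{\kappa L}G$. Then $G=\Theta\lambda^m/p_m^-$, which proves \eqref{GG}. Since $[Z,Y^*]=[Z^*,Y]=0$ and $\epsilon^2=-1$, we obtain \eqref{wasymp} for $\re\kappa\ge0$, and by evenness for all $\kappa$. Finally, $G_1=Y_1+Z_1$ and $2Y_1(s)=\int_0^sq-(m^2-1/4)/s$, which gives \eqref{G1}.
\end{proof}
\end{lem}

By a half-integer we mean an element of $\mathbb Z+1/2$.

\begin{cor}\label{eigs}
Apart from finitely many points, $\Lambda_m$ consists of numbers $\lambda_m(\xi)$, one for each large half-integer $\xi$, with a complete expansion
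\begin{equation}\label{expansion}
\lambda_m(\xi)\sim\frac{\pi^2\xi^2}{L^2}+\sum_{i\ge0}e_i(m)\xi^{-2i},\qquad e_0(m)=\frac{2G_1}L.
\end{equation}
\begin{proof}
Put $\kappa=ik$ in \eqref{wasymp}. By Rouch\'e's theorem the large positive zeros $k$ lie near the points $\pi\xi/L$, one near each. They satisfy $kL+\arg G(ik)=\pi\xi+\mathcal O(k^{-\infty})$. Because $G$ has real coefficients, $\arg G(ik)=-G_1/k+\cdots$ is an odd series. Inverting, we find that $k$ has an expansion in odd powers of $\xi$. Its square is \eqref{expansion}.
\end{proof}
\end{cor}

\subsection{The quotient of $w$ and $\tilde w$ when their large zeros are the same}
\begin{proof}[Proof of Theorem~\ref{square}]
Corollary~\ref{eigs} shows that $L=\tilde L$. By \eqref{hadamard}, the quotient $w(\lambda,m)/\tilde w(\lambda,n)$ is a constant multiple of $X/\tilde X$. Let $\kappa\to+\infty$ in \eqref{wasymp}. Since $X$ and $\tilde X$ are monic, we get the identity of formal series
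\begin{equation*}
X/\tilde X=\lambda^{n-m}\,G/\tilde G,
\end{equation*}
where $\tilde G$ belongs to $\tilde g$ and $n$. This gives the degrees. The left side is unchanged by the star. Multiplying the identity by its starred version and using \eqref{GG}, we obtain $X^2/\tilde X^2=\tilde Q_n/Q_m$. The last assertion holds because $X$ and $\tilde X$ are coprime.
\end{proof}

The theorem suggests our second condition on $g$.

\begin{hyp}\label{roots}
For all $j,m\ge1$, no point of $\Lambda_j$ is a multiple root of $Q_m$.
\end{hyp}

\section{The angular momenta of large eigenvalues}\label{labels}
The Cheeger deformation \cite{Cheeger} of $g\in\mathcal R$ is
\begin{equation}\label{cheeger}
g_t=ds^2+\frac{a(s)^2}{1+ta(s)^2}\,d\theta^2,\qquad t\ge0.
\end{equation}
It is a continuous path in $\mathcal R$ starting at $g$, and $L$ is constant along it. We write $\Lambda_m(t)$ for the sets belonging to $g_t$. No assumption on $g$ is needed in this section.

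\begin{thm}\label{tails}
Let $g\in\mathcal R$. For all $t\ge0$ outside a set of Hausdorff dimension at most $1/2$, the following is true. Suppose that for each large half-integer $\xi$ we are given an integer $m(\xi)\ge1$ and a point $\mu(\xi)\in\Lambda_{m(\xi)}(t)$, and that
\begin{equation}\label{muexp}
\mu(\xi)\sim\frac{\pi^2\xi^2}{L^2}+\sum_{i\ge0}\mu_i\xi^{-2i}
\end{equation}
for some real numbers $\mu_i$. Then $m(\xi)$ is eventually equal to a constant $m$, and the set of all $\mu(\xi)$ differs from $\Lambda_m(t)$ by a finite set.
\end{thm}

The exceptional set does not depend on the sequence. This is what will allow an arbitrary second metric. Let $\lambda_\nu(t)$, where $\nu=(n,m)$ and $m\ge1$, be the $n$th point of $\Lambda_m(t)$, and write $m_\nu=m$.

\begin{lem}\label{velocity}
The functions $\lambda_\nu$ are real analytic. For each $M>0$ there is a constant $C_0=C_0(g,M)$ such that
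\begin{equation}\label{speed}
\abs{\frac{d\lambda_\nu}{dt}-m_\nu^2}\le C_0\quad\text{for all $\nu$ and $0\le t\le M$}.
\end{equation}
For all but countably many $t$, the coefficients $e_0(m)$, $m\ge1$, of $g_t$ are distinct.
\begin{proof}
With $\chi_t=(1+ta^2)^{-1/4}$, the potential \eqref{bessel} of $g_t$ is
\begin{equation*}
V_m+tm^2+W_t,\qquad W_t=\frac{\chi_t''}{\chi_t}+\frac{a'\chi_t'}{a\chi_t}.
\end{equation*}
The function $W_t$ is independent of $m$, smooth on $[0,L]$, and analytic in $t$ with values in $C[0,L]$. For fixed $m$ the eigenvalues are simple, so they are analytic, and first order perturbation theory gives \eqref{speed} with $C_0=\sup\abs{\partial_tW_t}$. By \eqref{G1}, the difference $e_0(m)-e_0(j)$ is an affine function of $t$ with slope $m^2-j^2$.
\end{proof}
\end{lem}

\begin{lem}\label{bounded}
Let $\mathcal Z$ be the set of $t\ge0$ for which there is a sequence as in Theorem~\ref{tails} with $m(\xi)$ unbounded. Then $\mathcal Z$ has Hausdorff dimension at most $1/2$.
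\begin{proof}
For $M\in\mathbb N$, let $J_M$ be the set of $t\in[0,M]$ such that
\begin{equation}\label{weyl}
\#\set{\nu:r\le\sqrt{\lambda_\nu(t)}\le r+1}\le M(1+r)\quad\text{for all }r\ge0.
\end{equation}
On a closed surface the number of eigenvalues below $r^2$ is a constant times $r^2$, plus $\mathcal O(r)$ \cite{Hormander}. So the sets $J_M$ cover $[0,\infty)$. It is therefore enough to show, for every $M$ and every integer $k\ge5$, that $\mathcal Z\cap J_M$ has dimension at most $(k+3)/(2k-1)$. Constants below may depend on $g$, $M$, and $k$.

Let $\xi_j=3^j/2$, and let $\ell_0,\dots,\ell_{k-1}$ be the Lagrange interpolation polynomials for the nodes $9^{-i}$, $0\le i<k$. Fix $j$ and put $R=\xi_j$. A \emph{pattern} at scale $j$ consists of a half-integer $\xi\in[\xi_j,\xi_{j+k}]$ and indices $\nu,\nu_0,\dots,\nu_{k-1}$. To it we attach the function
\begin{equation}\label{Phi}
\Phi(t)=\left(\lambda_\nu(t)-\frac{\pi^2\xi^2}{L^2}\right)-\sum_{i=0}^{k-1}\ell_i(R^2/\xi^2)\left(\lambda_{\nu_i}(t)-\frac{\pi^2\xi_{j+i}^2}{L^2}\right)
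\end{equation}
and the number
\begin{equation*}
D=m_\nu^2-\sum_{i=0}^{k-1}\ell_i(R^2/\xi^2)\,m_{\nu_i}^2.
\end{equation*}
The $\ell_i$ are bounded on $[0,1]$, so \eqref{speed} gives $\abs{d\Phi/dt-D}\le C_1$ on $[0,M]$. Call the pattern \emph{transversal} if $\abs D\ge C_1+1$. Call it \emph{admissible} if, for some $t\in J_M$, each of the $k+1$ differences in large parentheses in \eqref{Phi} has modulus at most $R$.

We claim that there are at most $CR^{k+3}$ admissible patterns. There are $\mathcal O(R)$ choices of $\xi$. Choose $\mathcal O(R)$ points of $J_M$ so that every point of $J_M$ is within $1/R$ of one of them. Since $\lambda_\nu(t)\ge m_\nu^2/\max a^2$, all angular momenta in an admissible pattern are $\mathcal O(R)$. By \eqref{speed}, the $k+1$ differences are then $\mathcal O(R)$ at one of the chosen points. At that point the square root of each of the $k+1$ eigenvalues lies in a prescribed interval of bounded length. By \eqref{weyl} this leaves $\mathcal O(R)$ choices for each index, and the claim follows.

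For a transversal pattern, the set of $t\in[0,M]$ with $\abs{\Phi(t)}\le R^{1-2k}$ is an interval of length at most $2R^{1-2k}$. Let $\mathcal Z_j$ be the union of these intervals over the admissible transversal patterns at scale $j$. For $\delta>(k+3)/(2k-1)$ the series $\sum_j\xi_j^{k+3+(1-2k)\delta}$ converges. Hence the set of points lying in infinitely many $\mathcal Z_j$ has dimension at most $(k+3)/(2k-1)$.

It remains to show that a point $t\in J_M$ lying in only finitely many $\mathcal Z_j$ is not in $\mathcal Z$. Take a sequence as in Theorem~\ref{tails}, and write $\mu(\xi)=\lambda_{\nu(\xi)}(t)$ with $m_{\nu(\xi)}=m(\xi)$. Consider the pattern formed by $\xi\in[\xi_j,\xi_{j+k}]$ and $\nu(\xi),\nu(\xi_j),\dots,\nu(\xi_{j+k-1})$. By \eqref{muexp} it is admissible for large $j$. Interpolation reproduces polynomials in $\xi^{-2}$ of degree less than $k$, so \eqref{muexp} also gives $\Phi(t)=\mathcal O(R^{-2k})$, uniformly in $\xi$. For large $j$ the pattern therefore cannot be transversal, and
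\begin{equation}\label{msq}
\abs{m(\xi)^2-\sum_{i=0}^{k-1}\ell_i(\xi_j^2/\xi^2)\,m(\xi_{j+i})^2}\le C_1+1,\qquad\xi_j\le\xi\le\xi_{j+k}.
\end{equation}

Put $v_j=m(\xi_j)^2$ and let $S$ be the shift, $(Sv)_j=v_{j+1}$. The polynomial $\zeta^k-\sum_i\ell_i(9^{-k})\zeta^i$ vanishes at $\zeta=9^{-i}$ for $0\le i<k$. So the case $\xi=\xi_{j+k}$ of \eqref{msq} says that
\begin{equation*}
(S-9^{-(k-1)})\cdots(S-9^{-1})(S-1)v
\end{equation*}
is bounded. If $\abs c<1$ and $(S-c)u$ is bounded, then so is $u$. Thus $\abs{v_{j+1}-v_j}\le C_2$ for some $C_2$. The $v_j$ are perfect squares, so $m(\xi_j)>C_2$ forces $v_{j+1}=v_j$. Hence $v$ is bounded, and by \eqref{msq} so is $m(\xi)$.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{tails}]
Exclude $\mathcal Z$ and the countable set of Lemma~\ref{velocity}. Then $m(\xi)$ takes finitely many values. Let $m$ be one that is taken infinitely often. Comparing \eqref{muexp} with \eqref{expansion}, we find that $\mu(\xi)=\lambda_m(\xi)$ for all large $\xi$ with $m(\xi)=m$, and that $e_0(m)=\mu_0$. The last equation holds for at most one $m$.
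\end{proof}

\section{The determination of the metric}
\begin{thm}\label{main}
Let $g\in\mathcal R$ satisfy Assumptions~\ref{curv} and \ref{roots}. For all $t\ge0$ outside a set of Hausdorff dimension at most $1/2$, every smooth sphere of revolution isospectral to the metric $g_t$ of \eqref{cheeger} is isometric to $g_t$.
\begin{proof}
The curvatures of $g_t$ at the poles are $K_\pm+3t$, so $g_t$ satisfies Assumption~\ref{curv}. The coefficients of its polynomials $Q_m$ are polynomials in $t$. For fixed $\nu$ and $m$, the pair $(Q_m,\partial_\lambda Q_m)$ evaluated at $\lambda_\nu(t)$ is thus analytic in $t$, and it is nonzero at $t=0$. Hence $g_t$ satisfies Assumption~\ref{roots} for all but countably many $t$. Fix such a $t$ outside the exceptional set of Theorem~\ref{tails}.

Let $\tilde g\in\mathcal R$ be isospectral to $g_t$. Comparing the eigenvalues of odd multiplicity, as in \cite{BH}, we get $\tilde\Lambda_0=\Lambda_0(t)$. By the one-dimensional Weyl law the $j$th point of this set is asymptotic to $(\pi j/L)^2$, so $\tilde L=L$.

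Let $n\ge1$, and suppose $\tilde\Lambda_j=\Lambda_j(t)$ for all $j<n$. Remove these sets, with their multiplicities, from the two spectra. We see that each point of $\tilde\Lambda_n$ lies in $\Lambda_m(t)$ for some $m\ge n$. By Corollary~\ref{eigs} applied to $\tilde g$, the large points of $\tilde\Lambda_n$ satisfy \eqref{muexp}. Theorem~\ref{tails} provides a single $m\ge n$ such that $\tilde\Lambda_n$ and $\Lambda_m(t)$ differ by a finite set.

Now apply Theorem~\ref{square} to $g_t$ and $\tilde g$. A root of $\tilde X$ would be a multiple root of $Q_m$ lying in some $\Lambda_j(t)$ with $j\ge1$. Assumption~\ref{roots} excludes this, so $\tilde X=1$. Then $\deg X=n-m\le0$. Therefore $m=n$, $X=1$, and $\tilde\Lambda_n=\Lambda_n(t)$.

By induction this holds for all $n$, and Theorem~\ref{labelled} shows that $\tilde g$ is isometric to $g_t$.
\end{proof}
\end{thm}

To pass from measure to category we use the compactness theorem of Osgood, Phillips, and Sarnak \cite{OPS}, in the form which their proof establishes. Suppose that along a sequence of metrics on $S^2$ the area, the first positive eigenvalue, and the determinant of the Laplacian stay in a compact subset of $(0,\infty)$, and that each heat coefficient stays bounded. Then, after pulling back by diffeomorphisms, a subsequence converges in $C^\infty$ to a metric.

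\begin{cor}\label{generic}
The spectrally determined metrics form a dense $G_\delta$ subset of $\mathcal R$.
\begin{proof}
Metrics satisfying Assumption~\ref{curv} are dense. Let $g$ be one of them, and let $\chi\ge0$ be a nonzero smooth invariant function supported away from the poles. The metrics $(1+\tau\chi)g$, $\tau\ge0$, all have the same $K_\pm$ and $Q_m$. By \eqref{se}, each point of $\Lambda_j$, $j\ge1$, moves with velocity
\begin{equation*}
\frac{d\lambda}{d\tau}=-\lambda\,\frac{\int\chi\rho u^2\,dx}{\int(1+\tau\chi)\rho u^2\,dx}<0.
\end{equation*}
So Assumption~\ref{roots} holds for all but countably many $\tau$. Density now follows from Theorem~\ref{main} with $\tau$ and $t$ small.

Let $\mathcal F_k$ be the set of $g\in\mathcal R$ isospectral to some $\tilde g\in\mathcal R$ at Gromov--Hausdorff distance at least $1/k$ from $g$. The metrics that are not spectrally determined form the union of the $\mathcal F_k$, so it suffices to show that $\mathcal F_k$ is closed. Let $g^i\in\mathcal F_k$ converge to $g$, with partners $\tilde g^i$. The quantities in the compactness theorem are spectral invariants and depend continuously on the metric. Hence a subsequence of pullbacks of the $\tilde g^i$ converges to a metric $\tilde g$, which is isospectral to $g$ and at distance at least $1/k$ from it.

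Each of these pullbacks has a Killing field of unit $L^2$ norm. Killing fields satisfy the elliptic equation $\nabla^*\nabla\mathcal X=K\mathcal X$, with $K$ the Gauss curvature, so a further subsequence of them converges to a nonzero Killing field of $\tilde g$. The compact isometry group of $\tilde g$ thus contains a circle. In geodesic polar coordinates about a fixed point of this circle, $\tilde g$ has the form \eqref{metric}. Therefore $g\in\mathcal F_k$.
\end{proof}
\end{cor}

Positivity of the curvature is an open condition. So the corollary also shows that a generic smooth strictly convex surface of revolution in $\real^3$ is spectrally determined. We record a finite data version in the spirit of \cite{Bledsoe}, without a rate.

\begin{cor}[Conditional stability]
Let $g$ belong to the $G_\delta$ set of Corollary~\ref{generic}, and let $\mathcal K\subset\mathcal R$ be compact. For every $\alpha>0$ there are $N$ and $\eps>0$ with the following property. If the first $N$ eigenvalues of $\tilde g\in\mathcal K$ are within $\eps$ of those of $g$, then the Gromov--Hausdorff distance between $g$ and $\tilde g$ is less than $\alpha$.
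\begin{proof}
Otherwise a sequence of counterexamples with $N\to\infty$ and $\eps\to0$ has a limit point in $\mathcal K$. That limit is isospectral to $g$ but not isometric to it.
\end{proof}
\end{cor}

\section{Spheres with round caps}
Assumption~\ref{roots} holds whenever no $Q_m$ has a positive multiple root. This is a condition on the Taylor series at the poles alone, and we verify it in one case.

Suppose $a(s)=\sin s$ near $s=0$. For $\lambda=l(l+1)$ with an integer $0\le l<m$, the separated equation has the solution
\begin{equation*}
u=\cot^m(s/2)\;{}_2F_1\left(-l,\,l+1;\,1-m;\,\sin^2(s/2)\right).
\end{equation*}
The hypergeometric series terminates before a denominator vanishes. This solution has order $s^{-m}$ and contains no logarithm, so $p_m^-(l(l+1))=0$. By scaling, a cap of constant curvature $K_\pm>0$ gives
\begin{equation*}
p_m^\pm(\lambda)=\prod_{l=0}^{m-1}\bigl(\lambda-K_\pm\,l(l+1)\bigr).
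\end{equation*}
On the unit sphere, for example, $\Lambda_1\setminus\Lambda_2=\set2$, $Q_1=\lambda^2$, and $Q_2=\lambda^2(\lambda-2)^2$, in agreement with \eqref{squareid}. If instead $K_+/K_-$ is irrational, then every positive root of $Q_m$ is simple. Both assumptions hold, and Theorem~\ref{main} gives the following.

\begin{thm}
Let $g\in\mathcal R$ have constant positive curvatures $K_-$ and $K_+$ near its poles, with $K_+/K_-$ irrational, and let its profile be arbitrary elsewhere. Then $g_t$ is spectrally determined for all $t\ge0$ outside a set of Hausdorff dimension at most $1/2$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{AM} A.~Abbondandolo and M.~Mazzucchelli, \emph{Length spectrum rigidity and flexibility of spheres of revolution with one equator}, arXiv:2601.16804.

\bibitem{Bennewitz} C.~Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. \textbf{218} (2001), 131--132.

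\bibitem{Bledsoe} M.~Bledsoe, \emph{Stability of the inverse resonance problem on the line}, Inverse Problems \textbf{28} (2012), 105003.

\bibitem{BH} J.~Br\"uning and E.~Heintze, \emph{Spektrale Starrheit gewisser Drehfl\"achen}, Math. Ann. \textbf{269} (1984), 95--101.

\bibitem{Cheeger} J.~Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{A semi-classical inverse problem II: reconstruction of the potential}, in Geometric Aspects of Analysis and Mechanics, Progr. Math. 292, Birkh\"auser, 2011, 97--119.

\bibitem{DKN} T.~Daud\'e, N.~Kamran, and F.~Nicoleau, \emph{Inverse scattering at fixed energy on asymptotically hyperbolic Liouville surfaces}, arXiv:1409.6229.

\bibitem{DGS} E.~B. Dryden, V.~Guillemin, and R.~Sena-Dias, \emph{Semi-classical weights and equivariant spectral theory}, arXiv:1401.8285.

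\bibitem{DMS} E.~B. Dryden, D.~Macedo, and R.~Sena-Dias, \emph{Recovering $S^1$-invariant metrics on $S^2$ from the equivariant spectrum}, arXiv:1501.02830.

\bibitem{GGHN} D.~Gobin, B.~Gr\'ebert, B.~Helffer, and F.~Nicoleau, \emph{On uniqueness of radial potentials for given Dirichlet spectra with distinct angular momenta}, arXiv:2509.26485.

\bibitem{Gurarie} D.~Gurarie, \emph{Semiclassical eigenvalues and shape problems on surfaces of revolution}, J. Math. Phys. \textbf{36} (1995), 1934--1944.

\bibitem{Hochstadt} H.~Hochstadt, \emph{The inverse Sturm--Liouville problem}, Comm. Pure Appl. Math. \textbf{26} (1973), 715--729.

\bibitem{Hormander} L.~H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968), 193--218.

\bibitem{KST} A.~Kostenko, A.~Sakhnovich, and G.~Teschl, \emph{Inverse eigenvalue problems for perturbed spherical Schr\"odinger operators}, Inverse Problems \textbf{26} (2010), 105013.

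\bibitem{Levin} B.~Ya. Levin, \emph{Lectures on Entire Functions}, Transl. Math. Monogr. 150, Amer. Math. Soc., 1996.

\bibitem{MSW} M.~Marletta, R.~Shterenberg, and R.~Weikard, \emph{On the inverse resonance problem for Schr\"odinger operators}, Comm. Math. Phys. \textbf{295} (2010), 465--484.

\bibitem{Olver} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{OPS} B.~Osgood, R.~Phillips, and P.~Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. \textbf{80} (1988), 212--234.

\bibitem{Simon} B.~Simon, \emph{A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. \textbf{150} (1999), 1029--1057.

\bibitem{Zelditch} S.~Zelditch, \emph{The inverse spectral problem for surfaces of revolution}, J. Differential Geom. \textbf{49} (1998), 207--264.

\end{thebibliography}
\end{document}
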